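\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Qb{\overline{\mathbb Q}}
\def\bA{{\mathbf A}}
\def\phi{{\varphi}}
\def\v{{\varepsilon}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Symmetries and multipliers of iterates]{On symmetries and multipliers of iterates of endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an endomorphism of $\P^N$, $N\geq 2$, of degree $n\geq 2$. We prove that a general $A$ is determined up to conjugacy, among all endomorphisms of degree $n$, by the Jacobians of its iterates at their fixed points. Thus the multiplier spectrum morphism is generically injective in every dimension, as was shown by Ji and Xie for $N=1$. The proof has two parts. First, we show that two endomorphisms over $\Qb$ with the same Jacobians are related by a periodic correspondence, unless the logarithm of the Jacobian is cohomologous to a constant. Second, we describe the symmetries and decompositions of iterates for a Zariski dense class of endomorphisms, and deduce that for this class a periodic correspondence forces a conjugacy.
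\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an endomorphism of the complex projective space $\P^N$ of degree $n\geq 2$, that is, a map given by $N+1$ forms of degree $n$ without common zeros. Such maps form an irreducible affine variety $\End_n^N$, on which $\Aut(\P^N)$ acts by conjugation. The iterate $A^{\circ k}$ has $1+n^k+\dots+n^{Nk}$ fixed points, counted with multiplicity, and each of these points $x$ has a Jacobian
$$\lambda_k(A,x)=\det D_xA^{\circ k}.$$
We denote by $J_k(A)$ the multiset of these numbers. It depends only on the conjugacy class of $A$, and we ask to what extent the multisets $J_k(A)$ determine this class.

Coincidences between Jacobians are produced by symmetries and decompositions of iterates. Following Pakovich \cite{sym}, who studied these groups for $N=1$, we write $G(A)$ for the group of $\sigma\in\Aut(\P^N)$ such that
$$A\circ\sigma=\nu\circ A$$
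for some $\nu\in\Aut(\P^N)$, and $\widehat G(A)$ for the group of all $\nu$ arising in this way. The subgroups of $G(A)$ defined by the conditions $\nu={\rm id}$ and $\nu=\sigma$ are denoted by $\Sigma(A)$ and $\Aut(A)$. An element of $\Aut(A^{\circ k})$ permutes the fixed points of $A^{\circ k}$ and preserves their Jacobians. Similarly, the elementary transformation $U\circ V\to V\circ U$ changes none of the Jacobians (see \cite{rec} for $N=1$).

Both constructions are covered by the following notion. For $A,B\in\End_n^N$, a \emph{periodic correspondence} of $(A,B)$ is an irreducible subvariety $W\subsetneq\P^N\times\P^N$ that projects onto both factors and satisfies $(A^{\circ p},B^{\circ p})(W)=W$ for some $p\geq 1$. If such a subvariety exists, we say that $A$ and $B$ are \emph{linked}.

For $N=1$, McMullen \cite{Mc} proved that the multisets $J_k(A)$ determine the conjugacy class of $A$ up to finitely many choices, unless $A$ is a flexible Latt\`es map. Answering a question of McMullen and Poonen, Ji and Xie \cite{jx} showed that for a general $A$ there is only one choice. Versions involving only small periods were obtained by Huguin \cite{hug2} for polynomials and by Zhang \cite{zh} for rational functions. For $N\geq 2$, Hutz \cite{hutz} constructed families with constant multipliers, and Gauthier, Taflin and Vigny \cite{gtv} proved that a general endomorphism is determined by its multipliers up to finitely many choices. A finiteness theorem for H\'enon maps is due to Cantat and Dujardin \cite{cd}. The problem of extending generic injectivity to $N\geq 2$ is posed in \cite[Section 1]{jx} and \cite[Section 5.4.4]{xie}. Our main result solves this problem. Here and below, $N\geq 2$ and $n\geq 2$ are arbitrary.

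\begin{theorem}\label{main}
Let $\mathcal K$ be an infinite set of positive integers. Then there exist a finite subset $\mathcal K_0\subset\mathcal K$ and a non-empty Zariski open subset $\mathcal V\subset\End_n^N$ with the following property. If $A\in\mathcal V$, $B\in\End_n^N$, and $J_k(A)=J_k(B)$ for all $k\in\mathcal K_0$, then $B$ is conjugate to $A$.
\end{theorem}

Notice that the theorem imposes no condition on $B$, and that it uses only the products of the eigenvalues at periodic points. It implies that the symmetric functions of the multisets $J_k(A)$ generate the field of rational functions on the moduli space $\End_n^N/\Aut(\P^N)$. Our proof does not make $\mathcal K_0$ or $\mathcal V$ explicit.

The absolute values of the Jacobians already suffice, apart from the obvious ambiguity between $A$ and its complex conjugate $\overline A$.

\begin{theorem}\label{length}
There exists a proper real algebraic subset $\mathcal E\subset\End_n^N$ with the following property. If $A\notin\mathcal E$, $B\in\End_n^N$, and for every $k\geq 1$ the multisets of absolute values of the elements of $J_k(A)$ and $J_k(B)$ coincide, then $B$ is conjugate to $A$ or to $\overline A$.
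\end{theorem}

These theorems follow from two results of different nature. The first concerns endomorphisms that need not be general. Let $\mu_A$ be the measure of maximal entropy of $A$, and $|\Jac A|$ the absolute value of the complex Jacobian in the Fubini--Study metric. We set
$$\chi_A=\int\log|\Jac A|\,d\mu_A,\qquad \Var(A)=\lim_{k\to\infty}\frac1k\int\big(\log|\Jac A^{\circ k}|-k\chi_A\big)^2d\mu_A.$$
The limit exists, and it vanishes only if $\log|\Jac A|$ is cohomologous to a constant in $L^2(\mu_A)$ (see \cite{du}). In dimension one this happens only for Latt\`es maps, power maps and Chebyshev polynomials, by a theorem of Zdunik \cite{zd}.

\begin{theorem}\label{link}
Let $A,B\in\End_n^N$ be defined over $\Qb$, and $\Var(A)>0$. If $J_k(A)=J_k(B)$ for infinitely many $k$, then $A$ and $B$ are linked.
\end{theorem}

In fact, it is enough that $A$ and $B$ share a positive proportion of their Jacobians (Theorem \ref{rel}). Notice that the fibers of a periodic correspondence $W$ over periodic points of $B$ are mapped to themselves by iterates of $A$. Thus, if $A$ has no periodic subvarieties of dimension strictly between $0$ and $N$, then $W$ is generically finite over both factors.

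To state the second result, let us denote by $C$ the critical divisor of $A$. We call $A$ \emph{simple} if it satisfies the following conditions.
\begin{enumerate}[label=(S\arabic*)]
\item The divisor $C$ is reduced and irreducible, and $A^{\circ 2}$ maps it birationally onto its image.
\item The hypersurface $A^{\circ 2}(C)$ is not periodic.
\item The group $G(A)\cap\widehat G(A)$ is trivial.
\end{enumerate}
Simple endomorphisms fill an open subset of $\End_n^N$ in the classical topology (Proposition \ref{open}).

\begin{theorem}\label{rigid}
Let $A\in\End_n^N$ be simple. Then the following statements are true.
\begin{enumerate}[label=\roman*)]
\item The groups $G(A^{\circ k})$, $k\geq 2$, are trivial.
\item Every periodic correspondence of $(A,A)$ is the graph of an iterate $A^{\circ j}$, $j\geq 0$, or the transpose of such a graph.
\item Every $B\in\End_n^N$ linked with $A$ is conjugate to $A$.
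\end{enumerate}
\end{theorem}

This theorem is modeled on the results of Pakovich \cite{max} about rational functions with the maximal number of critical values, which play the corresponding role in \cite{jx}. Related properties of generic endomorphisms of $\P^N$ were established in \cite{fa} and \cite{irs}.

The idea behind Theorem \ref{link} is to regard $\log|\lambda_k(A,x)|$ as a random variable on a Galois group. For most $x$, its variance is asymptotic to $k\Var(A)$. On the other hand, its covariance with $\log|\lambda_k(B,y)|$ is $o(k)$, unless $A$ and $B$ are linked. Hence the two numbers cannot be equal. Equidistribution of Galois orbits was applied to multipliers by Huguin \cite{hug1}. For second moments we need a rate of convergence, and we take it from the quantitative form of Yuan's theorem \cite{yuan} proved by Yap \cite{yap}.

The paper has the following structure. In the second section, we study the groups $G(A)$ and the decompositions of iterates of simple endomorphisms. In the third section, we finish the proof of Theorem \ref{rigid}. The fourth section contains algebraic results about orbits meeting a hypersurface. In the fifth section, we combine them with equidistribution and prove Theorem \ref{link}. Finally, in the sixth section, we construct simple endomorphisms with $\Var(A)>0$ and deduce Theorem \ref{main} and Theorem \ref{length}.

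\section{Groups $G(A)$ and decompositions of iterates}

We denote by $\bA:\C^{N+1}\to\C^{N+1}$ a homogeneous lift of $A$, so that $C$ is the divisor of $\det D\bA$. We also set $V=A(C)$ and $V'=A^{\circ 2}(C)$.

For $N=1$, the group $G(A)$ is finite unless $A$ has only two critical values (see \cite{sym}). In higher dimension we use the following criterion.

\begin{lemma}\label{fin}
If $\Sigma(A)$ is trivial, then the groups $G(A)$ and $\widehat G(A)$ are finite.
\end{lemma}

\begin{proof}
The group $G(A)$ is algebraic, being the stabilizer of the linear span of the coordinates of $\bA$. If it is infinite, it contains a copy of $\mathbb G_a$ or $\mathbb G_m$. We lift this copy to an algebraic homomorphism $t\mapsto\sigma_t\in{\rm GL}_{N+1}(\C)$. Then $\bA\circ\sigma_t=\nu_t\circ\bA$ for another such homomorphism $\nu_t$.

For a vector $u\neq 0$, define integers $w(u)$ and $w'(u)$ by the conditions $\|\sigma_tu\|\asymp|t|^{w(u)}$ and $\|\nu_tu\|\asymp|t|^{w'(u)}$ as $t\to\infty$. Since $\|\bA(u)\|\asymp\|u\|^n$, we have $w'(\bA(u))=nw(u)$. As $\bA$ is surjective, all values of $w'$ are divisible by $n$. A non-trivial unipotent group $\nu_t$ has a vector with $w'=1$, so in the additive case $\nu_t$ is the identity for all $t$. In the multiplicative case, the weights of $\nu_t$ are values of $w'$, so $\nu_t$ is the identity whenever $t^n=1$. In both cases $\Sigma(A)$ is non-trivial.
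\end{proof}

\begin{lemma}\label{mon}
Assume that $C$ is reduced and irreducible, and that $A:C\to V$ is birational. Then the monodromy group of $A$ is the full symmetric group on $n^N$ symbols, and $\Sigma(A)$ is trivial.
\end{lemma}

\begin{proof}
The fundamental group of $\P^N\setminus V$ is generated by small loops around general points of $V$. By assumption, these loops act on a general fiber as transpositions, and a transitive group generated by transpositions is symmetric. The group $\Sigma(A)$ acts faithfully on a general fiber and commutes with the monodromy group. Since $n^N\geq 4$, it is trivial.
\end{proof}

\begin{lemma}\label{div}
Let $A$ be simple, and $\Delta$ a finite union of hypersurfaces such that $A^{-1}(\Delta)\subseteq\Delta\cup C$. Then $\Delta$ is empty.
\end{lemma}

\begin{proof}
For every irreducible hypersurface $D$, the preimage $A^{-1}(D)$ has a component distinct from $C$, since otherwise the topological degree of $A$ would be two. Choosing such a component for every component $D$ of $\Delta$, we obtain an injective, and hence bijective, self-map of the set of components of $\Delta$. Therefore, $A$ permutes these components, and the preimage of each of them has exactly one component distinct from $C$. By (S2), the hypersurface $V$ is not periodic, so it is not a component of $\Delta$. Thus $A^*\Delta=\Delta$ as divisors, whence $n\deg\Delta=\deg\Delta$.
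\end{proof}

\begin{theorem}\label{dec}
Let $A$ be simple, $x$ the generic point of $\P^N$, and $K_j=\C(A^{\circ j}(x))$. Then for every $q\geq 1$ each field $F$ with $K_q\subseteq F\subseteq K_0$ is one of the fields $K_j$.
\end{theorem}

\begin{proof}
We use induction on $q$. The case $q=1$ follows from Lemma \ref{mon}. Let $q\geq 2$. By the induction hypothesis, $FK_{q-1}=K_i$ for some $i$. If $i>0$, then $K_q\subseteq F\subseteq K_i$, and the hypothesis applies again. So assume that $FK_{q-1}=K_0$ and $F\neq K_0$.

Let $X$ be the fiber of $A^{\circ q}$ over a general point $z$. The field $K_{q-1}$ corresponds to the partition of $X$ into the fibers of $A^{\circ(q-1)}:X\to A^{-1}(z)$, which we call branches. The field $F$ corresponds to a monodromy-invariant partition of $X$ into blocks of size at least two. The equality $FK_{q-1}=K_0$ means that a block meets a branch in at most one point.

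Let $\tau$ be the permutation of $X$ induced by a small loop around a general point $z_0$ of $V'$. Since $V'\neq V$ by (S2), the point $z_0$ is not a critical value of $A$, so $\tau$ preserves every branch. The critical values of $A^{\circ(q-1)}$ form the union of the hypersurfaces $A^{\circ l}(C)$, $1\leq l\leq q-1$. If a point of $A^{-1}(z_0)$ lies on $A^{\circ l}(C)$, then $A^{\circ(l+1)}(C)=V'$, and (S2) gives $l=1$. By (S1), exactly one point of $A^{-1}(z_0)$ lies on $V$. Hence $\tau$ acts non-trivially on exactly one branch.

Take $u\in X$ with $\tau(u)\neq u$. The block of $u$ contains a point of another branch, and this point is fixed by $\tau$. So the block is preserved by $\tau$ and contains the two points $u$ and $\tau(u)$ of the same branch. This is a contradiction.
\end{proof}

\begin{corollary}\label{right}
Let $A$ be simple, and $A^{\circ k}=X\circ Y$, where $X$ and $Y$ are endomorphisms of $\P^N$. Then $Y=\sigma\circ A^{\circ j}$ for some $\sigma\in\Aut(\P^N)$ and $j\geq 0$.
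\end{corollary}

\begin{proof}
Theorem \ref{dec} gives this equality with a birational $\sigma$. Comparing topological degrees, we see that $\deg Y=n^j$. Since $A^{\circ j}$ is finite, no common factor appears in the composition, so $\deg Y=n^j\deg\sigma$ and $\deg\sigma=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}, i)]
Let $A^{\circ k}\circ\sigma=\nu\circ A^{\circ k}$ with $k\geq 2$. By Corollary \ref{right}, there are automorphisms $\sigma_1,\sigma_2$ such that
$$A\circ\sigma=\sigma_1\circ A,\qquad A^{\circ 2}\circ\sigma=\sigma_2\circ A^{\circ 2}.$$
Then $A\circ\sigma_1=\sigma_2\circ A$, so $\sigma_1\in G(A)\cap\widehat G(A)$ is the identity. Hence $\sigma\in\Sigma(A)$, and $\sigma$ is the identity by Lemma \ref{mon}.
\end{proof}

Since $\Aut(A^{\circ p})\subseteq G(A^{\circ 2p})$, it follows that for a simple $A$ all the groups $\Aut(A^{\circ p})$, $p\geq 1$, are trivial.

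\section{Periodic correspondences of simple endomorphisms}

In this section, $A$ is simple and $B\in\End_n^N$ is arbitrary.

\begin{lemma}\label{bir}
If $\Phi$ is a birational self-map of $\P^N$ such that $\Phi\circ A^{\circ p}=B^{\circ p}\circ\Phi$ for some $p\geq 1$, then $\Phi\in\Aut(\P^N)$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the union of the hypersurfaces contracted by $\Phi$. As $A$ and $B$ are finite, the equation implies that $A^{-p}(\Delta)\subseteq\Delta$. Applying Lemma \ref{div} to the union of $A^{-j}(\Delta)$, $0\leq j<p$, we see that $\Delta$ is empty. A birational map contracts every component of the Jacobian divisor of its homogeneous lift, and this divisor has degree $(N+1)(\deg\Phi-1)$. Thus $\deg\Phi=1$.
\end{proof}

Let $W$ be a periodic correspondence of $(A,B)$ of period $p$. We denote by $\Omega$ an algebraic closure of $\C(W)$ and by $(x,y)\in W(\Omega)$ the generic point. There is an automorphism $\theta$ of $\Omega$ over $\C$ such that
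$$\theta(x)=A^{\circ p}(x),\qquad\theta(y)=B^{\circ p}(y).$$
For $a\in\Z$ and $0\leq i<p$, set $x_{ap+i}=A^{\circ i}(\theta^a(x))$. Then $x_{j+1}=A(x_j)$ for all $j\in\Z$. The fields $K_j=\C(x_j)$ form a decreasing sequence, and $\theta(K_j)=K_{j+p}$.

The second half of the next proof uses the canonical base, a standard tool in the theory of difference fields (cf. \cite{ch}).

\begin{lemma}\label{graph}
There exists $s\in\Z$ such that $\C(y)\subseteq K_s$ and $\C(y)K_{s+p}=K_s$. In particular, $y=\Phi(x_s)$ for a dominant rational map $\Phi$ satisfying $\Phi\circ A^{\circ p}=B^{\circ p}\circ\Phi$.
\end{lemma}

\begin{proof}
Let $L$ be the algebraic closure of $K_0$ in $\C(x,y)$. It is finite over $K_0$, and $\theta(L)\subseteq L$. We first show that $L$ is contained in one of the fields $K_j$.

The decreasing sequence of fields $\theta^a(L)K_0$, $a\geq 0$, stabilizes at a field $E$ satisfying $\theta(E)K_0=E$. Since $[\theta(E):K_p]=[E:K_0]$, we have $E=\theta(E)\otimes_{K_p}K_0$. Thus the normal finite cover $\pi$ of $\P^N$ defined by $E/K_0$ is isomorphic to its normalized pullback by $A^{\circ p}$. Let $\Delta_j$ be the branch divisor of the normalized pullback of $\pi$ by $A^{\circ j}$. Then $\Delta_p=\Delta_0$, and $A^{-1}(\Delta_j)\subseteq\Delta_{j+1}\cup C$ because $A$ is \'etale outside $C$. By Lemma \ref{div}, the union of the $\Delta_j$ is empty. By purity of the branch locus, $\pi$ is unramified, and therefore $E=K_0$. Hence $L\subseteq K_{-ap}$ for $a$ large.

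Let now $Y\subset\P^N$ be the smallest subvariety that is defined over the algebraic closure of $K_0$ and contains $y$. Its dimension is $r=\dim W-N<N$. Let $F$ be the field of definition of $Y$ over $\C$. Since the extension $\C(x,y)/L$ is regular, $F\subseteq L$. Since $y$ is generic over $\C$, we have $F\neq\C$. Finally, $\theta(Y)=B^{\circ p}(Y)$, so $\theta(F)\subseteq F$.

The intersection of all the fields $K_j$ is $\C$, because a non-constant rational function of $A^{\circ j}$ has degree at least $n^j$. So there is a largest $s$ with $F\subseteq K_s$. By Theorem \ref{dec}, we have $FK_{s+p}=K_s$. As $\theta(F)\subseteq K_{s+p}$, this gives
$$[F:\theta(F)]\geq[K_s:K_{s+p}]=n^{Np}.$$
On the other hand, $[F:\theta(F)]$ is the number of conjugates of $Y$ over $\theta(F)$. Each of them is a component of $B^{-p}(\theta(Y))$ of degree $\deg Y$, while the degree of $B^{-p}(\theta(Y))$ is at most $n^{(N-r)p}\deg Y$. Thus $[F:\theta(F)]\leq n^{(N-r)p}$. We conclude that $r=0$, so that $Y=\{y\}$ and $F=\C(y)$.
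\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}, ii) and iii)]
Assume first that $B=A$. Then Lemma \ref{graph} also applies with the roles of $x$ and $y$ exchanged. Applying a large power of $\theta$ to the resulting inclusion, we see that $\C(y)$ contains some $K_t$. By Theorem \ref{dec} and the equality $\C(y)K_{s+p}=K_s$, we get $\C(y)=K_s$. So $\Phi$ is birational, and Lemma \ref{bir} shows that it lies in the trivial group $\Aut(A^{\circ p})$. Thus $y=x_s$, which proves ii).

Let now $B$ be arbitrary. The equality $\C(y)K_{s+p}=K_s$ means that $A^{\circ p}$ is injective on a general fiber of $\Phi$. Hence it maps this fiber bijectively onto a general fiber. Consider the components of the variety $\Phi(z)=\Phi(z')$ that pass through pairs of points of a general fiber. By the above, $(A^{\circ p},A^{\circ p})$ maps this finite set of components onto itself, so each of them is a periodic correspondence of $(A,A)$. By ii), it is the graph of some $A^{\circ j}$ or its transpose. Then $\Phi\circ A^{\circ j}=\Phi$, which forces $j=0$. Therefore $\Phi$ is birational, and it is an automorphism by Lemma \ref{bir}.

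After a conjugation we may assume that $B^{\circ p}=A^{\circ p}$. By Corollary \ref{right}, we have $B=\nu\circ A$ with $\nu\in\Aut(\P^N)$. Since $B$ commutes with $A^{\circ p}$, so does $\nu$. Thus $\nu$ is the identity and $B=A$.
\end{proof}

\section{Orbits and hypersurfaces}

In this section, $A,B\in\End_n^N$ are arbitrary. Degrees in products of projective spaces are taken in the Segre embedding, and the degree of a reducible variety is the sum of the degrees of its components. We use B\'ezout's inequality and two standard facts. A projection to some of the factors does not increase the degree. A proper subvariety of degree $D$ lies in the zero set of a non-zero form of degree at most $D$ in each group of variables.

\begin{lemma}\label{bez}
A hypersurface of degree $D$ in $\P^N$ contains at most $Dn^{(N-1)k}$ points of any fiber of $A^{\circ k}$, and at most $D(n^k+1)^{N-1}$ fixed points of $A^{\circ k}$.
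\end{lemma}

\begin{proof}
These finite sets are defined by forms of degree $n^k$ and $n^k+1$ respectively. We intersect the hypersurface with $N-1$ general linear combinations of these forms and apply B\'ezout's inequality.
\end{proof}

\begin{lemma}\label{ind}
Let $Q(y_0,\dots,y_r)$ be a non-zero form on $(\P^N)^{r+1}$ of degree at most $D$ in each group of variables. Let $0\leq b_0<\dots<b_r$ be integers such that $n^{b_{i+1}-b_i}>2D$ for all $i$. Then $Q(B^{\circ b_0}(y),\dots,B^{\circ b_r}(y))$ does not vanish identically.
\end{lemma}

\begin{proof}
For $r=0$ this is clear. For $r>0$, expand $Q$ in monomials in $y_r$ and apply the induction hypothesis to a non-zero coefficient. We see that the form
$$R(y,z)=Q(B^{\circ b_0}(y),\dots,B^{\circ b_{r-1}}(y),z)$$
is non-zero. Its degree in $y$ is at most $2Dn^{b_{r-1}}<n^{b_r}$. For a general $z$, the fiber $B^{-b_r}(z)$ has $n^{Nb_r}$ points, and by Lemma \ref{bez} they cannot all satisfy $R(y,z)=0$.
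\end{proof}

\begin{lemma}\label{elim}
Let $H\subset\P^N\times\P^N$ be a hypersurface of degree $D$. Then there is a non-zero form $Q$ on $(\P^N)^{N+1}$ of degree $O(D^{N+1})$ with the following property. If $\{x\}\times\P^N\not\subset H$ and $(x,y_i)\in H$ for $0\leq i\leq N$, then $Q(y_0,\dots,y_N)=0$.
\end{lemma}

\begin{proof}
The tuples $(x,y_0,\dots,y_N)$ in question form an open subset of an intersection of $N+1$ hypersurfaces of degree $O(D)$. Its closure has degree $O(D^{N+1})$, and its dimension is at most $N+(N+1)(N-1)<N(N+1)$. Hence its projection to $(\P^N)^{N+1}$ is a proper subvariety of degree $O(D^{N+1})$.
\end{proof}

The next statement is the source of periodic correspondences. Its proof uses the following theorem \cite{bgt}. If $F$ is a continuous self-map of a Noetherian space, $\xi$ is a point, and $H$ is a closed subset, then the set of $a\geq 0$ with $F^{\circ a}(\xi)\in H$ is the union of finitely many arithmetic progressions and a set of density zero.

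\begin{proposition}\label{dens}
Let $A$, $B$ and a hypersurface $H\subset\P^N\times\P^N$ be defined over $\Qb$. Let $x_a$ and $y_b$, $a,b\in\Z$, be points of $\P^N$ over an algebraically closed extension of $\Qb$, each of them generic over $\Qb$, such that $x_{a+1}=A(x_a)$ and $y_{b+1}=B(y_b)$. Assume that the set of $a\geq 0$ for which $(x_a,y_b)\in H$ for some $b\in\Z$ has positive upper density. Then $A$ and $B$ are linked.
\end{proposition}

\begin{proof}
Let $P$ be an equation of $H$, of degree at most $D$ in each group of variables. We consider pairs $(a,b)$ with $a\geq 0$ and $P(x_a,y_b)=0$, and show that $a-b$ is bounded.

Assume first that $b=-m<0$. Let $L$ be the algebraic closure of $\Qb(y_0)$ in $\Qb(x_0,y_0)$, and $e=[L:\Qb(y_0)]$. The point $y_{-m}$ has degree $n^{Nm}$ over $\Qb(y_0)$. So it has degree at least $n^{Nm}/e$ over $L$, and also over the regular extension $\Qb(x_0,y_0)$ of $L$. Its conjugates over $\Qb(x_0,y_0)$ lie in the fiber $B^{-m}(y_0)$ and satisfy the equation $P(x_a,\cdot)=0$, which is non-trivial because $x_a$ is generic. Lemma \ref{bez} gives $n^m\leq eD$. Thus $b$ is bounded from below, and after renumbering the points $y_b$ we may assume that $b\geq 0$ for all our pairs.

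Let $W_0$ be the subvariety over $\Qb$ with generic point $(x_0,y_0)$, and $N+r$ its dimension. It projects onto both factors, and $P(A^{\circ a}(x),B^{\circ b}(y))$ vanishes on it. For a general $z\in\P^N$, the equation $P(A^{\circ a}(x),z)=0$ cuts out on $W_0$ a subvariety $Y$ of dimension $N+r-1$ and degree $O(n^a)$. It contains the fibers of $W_0$ over all points $y\in B^{-b}(z)$, and these fibers have dimension at least $r$. Let us intersect $Y$ with the preimage of a general linear subspace of codimension $r$ in the first factor, and project the result to the second factor. We obtain a subvariety of dimension at most $N-1$ and degree $O(n^a)$ that contains $B^{-b}(z)$. By Lemma \ref{bez}, we have $n^b=O(n^a)$. Symmetrically, $n^a=O(n^b)$.

Therefore, for some $l\in\Z$ the set of $a\geq 0$ with $(x_a,y_{a+l})\in H$ has positive upper density. Let $\xi_a$ be the point of the scheme $(\P^N\times\P^N)_{\Qb}$ defined by $(x_a,y_{a+l})$, and $F=(A,B)$. Then $F(\x_a)=\xi_{a+1}$, so by \cite{bgt} we have $\xi_a\in H$ for all $a$ in an infinite arithmetic progression, say with difference $q$. The closure $Z$ of these points satisfies $F^{\circ q}(Z)\subseteq Z\subseteq H$. The closed sets $F^{\circ qj}(Z)$ stabilize at a set whose components are permuted by $F^{\circ q}$. One of these components contains some $\xi_a$, and hence projects onto both factors. It is a periodic correspondence.
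\end{proof}

\section{Galois conjugates of Jacobians}

\subsection{Preliminaries}
We refer to \cite{ds} for the basic properties of the measure $\mu_A$. It is mixing, satisfies $A^*\mu_A=n^N\mu_A$, and equals $T_A^N$. Here $T_A=\omega+dd^cg_A$ is the Green current, $\omega$ is the Fubini--Study form, and $g_A$ is H\"older continuous. By the theorems of Briend and Duval \cite{bd}, we have $\chi_A\geq\frac N2\log n$, and the number of repelling fixed points of $A^{\circ k}$ is $(1+o(1))n^{Nk}$.

We work with the function
$$\phi=\log|\Jac A|-\chi_A-(N+1)(g_A\circ A-g_A).$$
It is bounded from above, has zero mean for $\mu_A$, and satisfies
\begin{equation}\label{ddc}
dd^c\phi=[C]-(N+1)(n-1)T_A.
\end{equation}
For a fixed point $x$ of $A^{\circ k}$, the chain rule gives
\begin{equation}\label{sum}
\sum_{i=0}^{k-1}\phi(A^{\circ i}(x))=\log|\lambda_k(A,x)|-k\chi_A.
\end{equation}
The function $e^\phi$ is H\"older continuous, and $\mu_A\{\phi\leq-m\}=O(e^{-cm})$ for some $c>0$ (see \cite[Section 2]{du}). By \cite[Theorem C]{du},
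\begin{equation}\label{var}
\Var(A)=\int\phi^2d\mu_A+2\sum_{l\geq 1}\int\phi\cdot(\phi\circ A^{\circ l})\,d\mu_A,
\end{equation}
and if $\Var(A)=0$, then $\phi=u\circ A-u$ almost everywhere for some $u\in L^2(\mu_A)$.

We denote by $\psi$ the function associated in the same way with $B$, and set
$$\phi_m=\max(\phi,-m),\qquad\psi_m=\max(\psi,-m),\qquad m\geq 1.$$
These functions have a common H\"older exponent and H\"older norms $O(e^m)$. Moreover, $\phi_m-\phi$ and $\psi_m-\psi$ have $L^2$-norms $O(e^{-cm})$ for the respective measures. Here and below, $c$ is a positive constant that may decrease from line to line.

In the rest of this section, all the endomorphisms are defined over a number field $K\subset\C$. For an algebraic point $z$ and a function $h$, we write $\langle h\rangle_z$ for the mean value of $h$ on the $\Gal(\Qb/K)$-orbit of $z$. The following is \cite[Theorem 1.2]{yap} for points of canonical height zero.

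\begin{theorem}[Yap]\label{yap}
Let $X$ be a smooth projective variety over $K$, and $F$ a polarized endomorphism of $X$ with equilibrium measure $\mu$ on $X(\C)$. Then there are constants $c_1,c_2,c_3$ with the following property. For every smooth real function $h$ on $X(\C)$ and every $\v>0$, there is a hypersurface over $K$ of degree at most $c_1\v^{-c_2}$ such that every preperiodic point $z$ outside it satisfies
$$\Big|\langle h\rangle_z-\int h\,d\mu\Big|\leq c_3(1+\|h\|_{C^3})\,\v.$$
\end{theorem}

We apply this theorem to $\P^N$, and to $\P^N\times\P^N$ with $F=(A,B)$ and $\mu=\mu_A\times\mu_B$.

\begin{corollary}\label{eq}
Let $h_m$, $m\geq 1$, be real functions on $X(\C)$ with a common H\"older exponent and H\"older norms $e^{O(m)}$. Then for every $m$ there is a hypersurface of degree $e^{O(m)}$ outside which all periodic points $z$ satisfy $|\langle h_m\rangle_z-\int h_m\,d\mu|\leq e^{-m}$.
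\end{corollary}

\begin{proof}
By convolution, $h_m$ can be approximated within $e^{-m}/4$ by a smooth function of $C^3$-norm $e^{O(m)}$. We apply Theorem \ref{yap} to this function.
\end{proof}

Let $Z_m\subset\P^N$ be the union of the hypersurfaces given by Corollary \ref{eq} for $\phi_m$ and $\psi_m$. Let $H_m\subset\P^N\times\P^N$ be the hypersurface given by it for the function $\phi_m(x)\psi_m(y)$. Enlarging the $H_m$ recursively, we may assume that
\begin{equation}\label{nest}
H_m\cup(A,{\rm id})^{-1}(H_m)\subseteq H_{m+1}.
\end{equation}
The degrees remain $e^{O(m)}$. Let $Q_m$ be the form associated with $H_m$ by Lemma \ref{elim}. We fix $\delta>0$ so small that the degrees of $Z_m$, $H_m$ and $Q_m$ are $O(n^{m/(8\delta)})$, both for the pair $(A,B)$ and for the pair $(A,A)$. For a period $k$, we set
$$M=\lfloor\delta k\rfloor.$$
Thus for $m\leq M$ all these degrees are $O(n^{k/8})$.

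We shall construct hypersurfaces $\Theta_k\subset\P^N$ of degree $O(n^{3k/4})$. Let $k$ run over an infinite set. A sequence $x=x_k$ of fixed points of $A^{\circ k}$ is called \emph{admissible} if the cycle of $x_k$ does not meet $\Theta_k$. The same definition applies to $B$. By Lemma \ref{bez}, the number of fixed points whose cycles meet $\Theta_k$ is
\begin{equation}\label{few}
O(kn^{(N-1/4)k})=o(n^{Nk}).
\end{equation}
To begin with, we include in $\Theta_k$ all $Z_m$ with $m\leq M$. We also enumerate the hypersurfaces over $\Qb$, and include in $\Theta_k$ the longest initial segment of this list whose total degree is at most $k$. So admissible cycles eventually avoid any given hypersurface over $\Qb$. Further components are added to $\Theta_k$ in the proofs of Proposition \ref{pvar} and Lemma \ref{row}.

From now on, $x$ and $y$ are admissible sequences for $A$ and $B$, and $x'$, $y'$ denote arbitrary points of their cycles. The implied constants do not depend on $k$, $m$, $x'$, $y'$. We set
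$$\rho(x',y')=\langle\phi_M\otimes\psi_M\rangle_{(x',y')}.$$

\begin{lemma}\label{tail}
For $1\leq m\leq M$, the following statements are true.
\begin{enumerate}[label=\roman*)]
\item We have $\langle\phi_M\rangle_{x'}=O(e^{-cM})$, and the proportion of conjugates of $x'$ at which $\phi\leq-M$ is $O(e^{-cM})$.
\item We have $\langle(\phi_m-\phi_M)^2\rangle_{x'}=O(e^{-cm})$.
\item We have $\rho(x',y')=O(1)$. If $(x',y')\notin H_m$, then $\rho(x',y')=O(e^{-cm})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x'\notin Z_m$ and $\int\phi_m\,d\mu_A=O(e^{-cm})$, we have $\langle\phi_m\rangle_{x'}=O(e^{-cm})$. For $m<M$, the function $\phi_m-\phi_{m+1}$ takes values in $[0,1]$, equals one where $\phi\leq-m-1$, and has mean $O(e^{-cm})$ on the orbit of $x'$. This gives i), and the triangle inequality in $L^2$ gives ii). The same statements hold for $\psi$ and $y'$. By the Cauchy--Schwarz inequality,
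\begin{equation}\label{trunc}
\rho(x',y')=\langle\phi_m\otimes\psi_m\rangle_{(x',y')}+O(e^{-cm}).
\end{equation}
Taking $m=1$, we obtain the first part of iii). The second part follows from \eqref{trunc} and the definition of $H_m$.
\end{proof}

\subsection{Variance and covariance}
We regard
$$S(\tau)=\sum_{i=0}^{k-1}\phi_M\big(\tau A^{\circ i}(x)\big),\qquad S'(\tau)=\sum_{j=0}^{k-1}\psi_M\big(\tau B^{\circ j}(y)\big)$$
as random variables on the group $\Gal(\Qb/K)$ with its Haar measure, and denote the expectation by $\mathbb E$. Then
\begin{equation}\label{cov}
\mathbb E(SS')=\sum_{i,j\in\Z/k\Z}\rho\big(A^{\circ i}(x),B^{\circ j}(y)\big).
\end{equation}

\begin{proposition}\label{pvar}
We have $\mathbb E(S^2)=(\Var(A)+o(1))k$ as $k\to\infty$.
\end{proposition}

\begin{proof}
We use the above notation with $B=A$ and $y=x$. The function $\rho$ is then symmetric, so every term of \eqref{cov} has the form $\rho(x',A^{\circ l}(x'))$ with $0\leq l\leq k/2$.

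Set $m=\lfloor\delta l\rfloor$, so that $\deg H_m=O(n^{l/8})$. If $l$ exceeds a certain constant, then $H_m$ does not contain the graph of $A^{\circ l}$, by Lemma \ref{ind}. Hence the points $z$ with $(z,A^{\circ l}(z))\in H_m$ form a hypersurface of degree $O(n^{9l/8})=O(n^{9k/16})$. We add all these hypersurfaces to $\Theta_k$. Lemma \ref{tail} now gives
$$\rho(x',A^{\circ l}(x'))=O(e^{-cl}),\qquad 0\leq l\leq k/2.$$

For fixed $l$ and $m$, the mean of $\phi_m\cdot(\phi_m\circ A^{\circ l})$ on the orbit of $x'$ tends to the integral of this function, uniformly in $x'$. This follows from Corollary \ref{eq}, since admissible cycles eventually avoid any given hypersurface. Letting $m\to\infty$ in \eqref{trunc}, we see that $\rho(x',A^{\circ l}(x'))$ tends uniformly to $\int\phi\cdot(\phi\circ A^{\circ l})\,d\mu_A$. The proposition follows from \eqref{cov} and \eqref{var} by dominated convergence.
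\end{proof}

\begin{lemma}\label{row}
For $1\leq m\leq M$, the set of $j\in\Z/k\Z$ such that $(x',B^{\circ j}(y))\in H_m$ is covered by $4N$ intervals of length $O(m)$.
\end{lemma}

\begin{proof}
Choose a constant $c_0$ such that $n^{c_0m}>2\deg Q_m$ for all $m$. Consider integers $0=b_0<\dots<b_N\leq k/4$ with gaps at least $c_0m$. By Lemma \ref{ind}, the equation
$$Q_m\big(B^{\circ b_0}(z),\dots,B^{\circ b_N}(z)\big)=0$$
defines a hypersurface, of degree $O(n^{3k/8})$. We add these $O(k^{N+1})$ hypersurfaces to $\Theta_k$. For each $m\leq M$, we also add a hypersurface of degree $O(n^{k/8})$ containing all $z$ with $\{z\}\times\P^N\subset H_m$.

By the defining property of $Q_m$, an interval of length $k/4$ now cannot contain $N+1$ elements of our set with gaps at least $c_0m$. So the part of the set lying in such an interval is covered by $N$ intervals of length $c_0m$.
\end{proof}

\begin{proposition}\label{pcov}
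If $A$ and $B$ are not linked, then $\mathbb E(SS')=o(k)$ as $k\to\infty$.
\end{proposition}

\begin{proof}
Assume that $|\mathbb E(SS')|\geq\v k$ for some $\v>0$ and all $k$ in an infinite set. Write $z_{ij}=(A^{\circ i}(x),B^{\circ j}(y))$. By Lemma \ref{row}, for $m\leq M$ the number of pairs $(i,j)$ with $z_{ij}\in H_m$ is $O(mk)$. So Lemma \ref{tail} yields, for every fixed $m_0$,
$$\sum_{z_{ij}\notin H_{m_0}}|\rho(z_{ij})|=O\Big(k\sum_{m\geq m_0}me^{-cm}+k^2e^{-cM}\Big).$$
We fix $m_0$ such that this sum is at most $\v k/2$ for large $k$, and set $H=H_{m_0}$.

Let us call $i\in\Z/k\Z$ \emph{marked} if $z_{ij}\in H$ for some $j$. The terms of \eqref{cov} are bounded, and for each $i$ there are only boundedly many $j$ with $z_{ij}\in H$. Hence at least $\v'k$ residues are marked, where $\v'>0$ does not depend on $k$. Replacing $x$ by a suitable point of its cycle, we may assume that for every $L\leq k$ at least $\v'L$ of the residues $0,\dots,L-1$ are marked. Indeed, it suffices to start where the partial sums of the centered indicator function of the marked residues are minimal.

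Fix a non-principal ultrafilter on our set of periods $k$; the words ``for most $k$'' refer to it. Let $R$ be the set of integers $a\geq 0$ that are marked for most $k$. It has at least $\v'L$ elements in every interval $[0,L)$. For $a\in R$ and most $k$, choose a residue $j_k(a)$ with $z_{a,j_k(a)}\in H$. We call $a,a'\in R$ equivalent if there is an integer $b$ such that $j_k(a)\equiv j_k(a')+b\pmod k$ for most $k$.

There are at most $4N$ equivalence classes. Indeed, take $4N+1$ elements $a$ of $R$, and let $m$ be the sum of $m_0$ and the largest of them. By \eqref{nest}, all the points $(x,B^{\circ j_k(a)}(y))$ lie in $H_m$. By Lemma \ref{row}, two of the residues $j_k(a)$ differ by $O(m)$, and this bound does not depend on $k$. So two of the chosen elements are equivalent.

Consequently, some class $R'$ has positive upper density. Fix $a_0\in R'$. For $a,b\in\Z$, the sequences
$$\big(A^{\circ a}(x_k)\big)_k,\qquad\big(B^{\circ(j_k(a_0)+b)}(y_k)\big)_k,$$
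with exponents taken modulo $k$, define points $\mathbf x_a$ and $\mathbf y_b$ of $\P^N$ over the ultrapower of $\Qb$. These points are generic over $\Qb$, because admissible cycles eventually avoid any given hypersurface. Moreover, for every $a\in R'$ there is an integer $b$ with $(\mathbf x_a,\mathbf y_b)\in H$. By Proposition \ref{dens}, the endomorphisms $A$ and $B$ are linked.
\end{proof}

\subsection{Relations between Jacobians}
The following theorem is a more general form of Theorem \ref{link}.

\begin{theorem}\label{rel}
Let $A,B_1,\dots,B_r\in\End_n^N$ be defined over $\Qb$, with $\Var(A)>0$, and let $e_1,\dots,e_r$ be integers. Assume that for some $\v>0$ and infinitely many $k$ there are at least $\v n^{Nk}$ tuples $(x,y_1,\dots,y_r)$ of fixed points of $A^{\circ k},B_1^{\circ k},\dots,B_r^{\circ k}$, no two of which agree in any position, whose Jacobians are non-zero and satisfy
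\begin{equation}\label{mult}
\lambda_k(A,x)=\prod_{s=1}^r\lambda_k(B_s,y_s)^{e_s}.
\end{equation}
Then $A$ is linked with one of $B_1,\dots,B_r$.
\end{theorem}

\begin{proof}
We take the same $K$ and $\delta$ for all the pairs $(A,B_s)$, and the union of the corresponding hypersurfaces $\Theta_k$. By \eqref{few}, for infinitely many $k$ we can choose a tuple satisfying \eqref{mult} all of whose entries are admissible. Let $S,S_1,\dots,S_r$ be the corresponding random variables. They are $O(k^2)$ everywhere.

By Lemma \ref{tail}, i), outside an event of probability $O(ke^{-cM})$ none of the terms of these sums is affected by the truncation. Relation \eqref{mult} is preserved by $\Gal(\Qb/K)$. So, outside this event, \eqref{sum} gives
$$S-\sum_se_sS_s=k\Big(\sum_se_s\chi_{B_s}-\chi_A\Big).$$
Let us multiply this equality by $S$ and take expectations. Since $\mathbb E(S)=O(ke^{-cM})$, we obtain
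$$\mathbb E(S^2)=\sum_se_s\,\mathbb E(SS_s)+o(1).$$
The left side is asymptotic to $k\Var(A)$, by Proposition \ref{pvar}. If $A$ is linked with none of the $B_s$, then the right side is $o(k)$, by Proposition \ref{pcov}. This contradicts the assumption $\Var(A)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{link}]
The equality $J_k(A)=J_k(B)$ allows us to pair the fixed points of $A^{\circ k}$ and $B^{\circ k}$, listed with multiplicity, so that paired points have equal Jacobians. By \cite{bd}, all but $o(n^{Nk})$ pairs consist of repelling points. Such points have multiplicity one and non-zero Jacobians, so Theorem \ref{rel} applies with $r=1$.
\end{proof}

\section{General endomorphisms}

We start with a sufficient condition for the variance to be positive.

\begin{lemma}\label{pos}
Assume that the support of $\mu_A$ contains a repelling fixed point $z_0$ with $|\lambda_1(A,z_0)|<n^{N/2}$. Then $\Var(A)>0$.
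\end{lemma}

\begin{proof}
Assume the contrary. Then $\phi=u\circ A-u$ almost everywhere, where $u\in L^2(\mu_A)$ has zero mean. Let $\Lambda=n^{-N}A_*$ be the operator of averaging over the fibers of $A$. On $L^2(\mu_A)$, it is adjoint to the composition with $A$, and $\Lambda(u\circ A)=u$. Therefore,
$$\sum_{j=1}^m\Lambda^j\phi=u-\Lambda^mu.$$
By \eqref{ddc} and the equality $A_*T_A=n^{N-1}T_A$, we have
$$dd^c\Lambda^j\phi\geq-(N+1)(n-1)n^{-j}T_A.$$
Since $T_A$ has bounded potentials, the Chern--Levine--Nirenberg inequality shows that $T_A$-plurisubharmonic functions with zero $\mu_A$-mean are uniformly bounded from above. So $\Lambda^j\phi\leq{\rm const}\cdot n^{-j}$. By mixing, $\Lambda^mu$ tends weakly to zero. It follows that $u$ is essentially bounded from above.

On the other hand, $\phi(z_0)<0$, by \eqref{sum} and the inequality $\chi_A\geq\frac N2\log n$. Choose a neighborhood $U$ of $z_0$ on which $\phi\leq-\v<0$ and on which there is an inverse branch $h:U\to U$ of $A$. We have $\mu_A(U)>0$, and $\mu_A(h(E))=n^{-N}\mu_A(E)$ for Borel sets $E\subseteq U$. Hence for almost all $z\in U$ and all $m$,
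$$u(h^{\circ m}(z))=u(z)-\sum_{i=1}^m\phi(h^{\circ i}(z))\geq u(z)+m\v.$$
This contradicts the essential upper bound for $u$.
\end{proof}

\begin{lemma}\label{gen}
There is a non-empty Zariski open subset of $\End_n^N$ whose elements satisfy (S1) and (S3) and have no fixed points on $A^{\circ 2}(C)$.
\end{lemma}

\begin{proof}
The conditions are constructible, so it is enough to check that each of them holds on a Zariski dense set.

The map $(\bA,\mathbf z)\mapsto D\bA(\mathbf z)$, $\mathbf z\neq 0$, is a submersion to the space of square matrices. The determinant hypersurface is smooth outside a subset of codimension four in this space. By generic smoothness, for a general $A$ the divisor $C$ is smooth outside a subset of codimension at least four in $\P^N$. A reducible or non-reduced divisor is singular in codimension at most two, so $C$ is reduced and irreducible.

Next, fix points $z\neq z'$. We claim that the endomorphisms for which both points are critical and $A(z)=A(z')$ form a set of codimension at least $N+2$. We may take for $z$ and $z'$ the first two coordinate points. Let $u_0,\dots,u_N$ and $v_0,\dots,v_N$ be the columns of $D\bA$ at the corresponding basis vectors. Up to constant factors, they are distinct coefficient vectors of $\bA$, except that $u_1=v_0$ if $n=2$. The equality $A(z)=A(z')$ says that the non-zero vectors $u_0$ and $v_1$ are proportional, which imposes $N$ conditions. If $n\geq 3$, the vanishing of the two determinants imposes two more conditions, on disjoint sets of remaining columns. If $n=2$, then $u_0$ and $u_1$ are linearly independent, since $A$ does not contract the line through $z$ and $z'$. So the two determinants again impose two conditions, on $u_2,\dots,u_N$ and on $v_2,\dots,v_N$. This proves the claim. Thus for a general $A$ such pairs $(z,z')$ form a set of dimension at most $N-2$, and $A:C\to V$ is birational.

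Let us fix such an $A$ and replace it by $\alpha\circ A$ with a general $\alpha\in\Aut(\P^N)$. This preserves $C$ and replaces $V$ by $\alpha(V)$. The pairs $z\neq z'$ with $A(z)=A(z')$ form a set of dimension $N$. For each of them, the condition $z,z'\in\alpha(V)$ has codimension two in $\Aut(\P^N)$. Hence $A$ is generically injective on $\alpha(V)$, and $\alpha\circ A$ satisfies (S1). Further,
$$G(\alpha\circ A)=G(A),\qquad\widehat G(\alpha\circ A)=\alpha\circ\widehat G(A)\circ\alpha^{-1},$$
and these groups are finite by Lemma \ref{mon} and Lemma \ref{fin}. Since $\Aut(\P^N)$ is connected and has trivial center, their intersection is trivial for a general $\alpha$. This gives (S3).

Finally, the variety of pairs $(A,z)$ with $A(z)=z$ is irreducible and finite over $\End_n^N$. The closed condition $z\in A^{\circ 2}(C)$ fails for the power map and the point $(1:\dots:1)$. Hence a general $A$ has no fixed points on $A^{\circ 2}(C)$.
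\end{proof}

\begin{proposition}\label{open}
There is a non-empty subset $\mathcal U\subset\End_n^N$, open in the classical topology, that consists of simple endomorphisms with $\Var(A)>0$.
\end{proposition}

\begin{proof}
Let $P(z)=z^n+\frac{11}{10}z$, and let $A_0$ be the extension to $\P^N$ of the map
$$(z_1,\dots,z_N)\mapsto(P(z_1),\dots,P(z_N)).$$
The origin is a repelling fixed point of $A_0$ with Jacobian $(11/10)^N<n^{N/2}$. It lies in the support of $\mu_{A_0}$, which is the product of $N$ copies of $\mu_P$. Fix a small ball around the origin. For $A$ close to $A_0$, an inverse branch of $A$ contracts this ball towards a repelling fixed point. The ball meets the support of $\mu_A$, since $\mu_A$ depends continuously on $A$. As the support is closed and backward invariant, it contains the fixed point. So $\Var(A)>0$ by Lemma \ref{pos}.

The point at infinity of the first coordinate axis is a fixed point of $A_0$ with zero differential. Hence every $A$ close to $A_0$ has an attracting fixed point whose basin meets $C$, and therefore meets $A^{\circ 2}(C)$. If $A^{\circ 2}(C)$ were periodic, it would contain this fixed point. Thus we can take for $\mathcal U$ the intersection of a small neighborhood of $A_0$ with the set provided by Lemma \ref{gen}.
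\end{proof}

Notice that every non-empty Zariski open subset of $\End_n^N$ contains points of $\mathcal U$ defined over $\Qb$. Let us also recall that the elementary symmetric functions of $J_k(A)$ are regular functions on $\End_n^N$ defined over $\Q$, since the scheme of fixed points of $A^{\circ k}$ is finite and flat over $\End_n^N$.

\begin{proof}[Proof of Theorem \ref{main}]
The pairs $(A,B)$ with $J_k(A)=J_k(B)$ for all $k\in\mathcal K$ form a Zariski closed set defined over $\Q$. By the Noetherian property, it is already defined by the periods from a finite subset $\mathcal K_0$. Let $\mathcal B$ be the set of $A$ for which there is such a pair with $B$ not conjugate to $A$. This set is constructible over $\Q$, and we must show that it is not Zariski dense.

If it is dense, it contains a non-empty Zariski open set, and hence a point $A\in\mathcal U$ defined over $\Qb$. The corresponding $B$ form a non-empty constructible set over $\Qb$, so we can choose $B$ over $\Qb$ as well. By Theorem \ref{link}, the endomorphisms $A$ and $B$ are linked. By Theorem \ref{rigid}, they are conjugate, which is a contradiction.
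\end{proof}

\begin{proof}[Proof of Theorem \ref{length}]
Consider the quadruples $(A_1,A_2,B_1,B_2)$ such that, for every $k$, the multisets $J_k(A_1)$, $J_k(A_2)$, $J_k(B_1)$, $J_k(B_2)$ admit orderings $(a_i)$, $(a_i')$, $(b_i)$, $(b_i')$ with
$$a_ia_i'=b_ib_i'\quad\text{for all }i.$$
They form a Zariski closed set $\mathcal Z$ defined over $\Q$, because the map sending a tuple of numbers to its elementary symmetric functions is finite. Let $\mathcal B$ be the constructible set of pairs $(A_1,A_2)$ that extend to a quadruple in $\mathcal Z$ with $A_1$ conjugate to neither $B_1$ nor $B_2$.

Assume that $\mathcal B$ is Zariski dense. As above, we can then find such a quadruple over $\Qb$ with $A_1\in\mathcal U$ and $A_2$ not conjugate to $A_1$. For all but $o(n^{Nk})$ indices $i$, the four corresponding fixed points are repelling and $a_i=b_ib_i'(a_i')^{-1}$. By Theorem \ref{rel}, the endomorphism $A_1$ is linked with one of $A_2,B_1,B_2$, in contradiction with Theorem \ref{rigid}.

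Thus the Zariski closure of $\mathcal B$ is a proper subvariety. Let $\mathcal E$ be the set of $A$ such that $(A,\overline A)$ lies in this closure. It is a proper real algebraic subset, since the pairs $(A,\overline A)$ are Zariski dense in $\End_n^N\times\End_n^N$. If $A$ and $B$ satisfy the conditions of the theorem, then $(A,\overline A,B,\overline B)\in\mathcal Z$ and $(A,\overline A)\notin\mathcal B$. So $A$ is conjugate to $B$ or to $\overline B$.
\end{proof}

\end{document}
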